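\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\BK}{\operatorname{BK}}
\newcommand{\Vol}{\operatorname{Vol}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[A sharp curvature threshold for uniformization]{A sharp curvature threshold at infinity for the uniformization of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete K\"ahler manifold of dimension $n\ge3$ with maximal volume growth and asymptotically nonnegative Ricci curvature. Suppose that its bisectional curvature is at least $-c/r^2$ outside a compact set, with $c<1$ in the Fubini--Study normalization. We prove that $M$ is a resolution of a finite quotient of $\C^n$, and is biholomorphic to $\C^n$ if it is Stein. No upper curvature bound is assumed. The result fails for every $c>1$, and for $n=2$.
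\end{abstract}
\maketitle

\section{Introduction}

Yau's uniformization conjecture \cite{Y} asserts that a complete noncompact K\"ahler manifold with positive bisectional curvature is biholomorphic to $\C^n$. For bounded curvature, Chau and Tam proved it under maximal volume growth \cite{CT1} and under average quadratic curvature decay \cite{CT2}. When the curvature is positive, these two hypotheses turned out to be equivalent (see \cite{L2}). Liu \cite{L3} then removed the curvature bound, and Lee and Tam \cite{LT1} gave a second proof.

\begin{thm}[Liu]\label{liu}
A complete noncompact K\"ahler manifold with nonnegative bisectional curvature and maximal volume growth is biholomorphic to $\C^n$.
\end{thm}

More recently, surfaces of positive sectional curvature were uniformized in \cite{DPS}, and a proof of the full conjecture was announced in \cite{O}. All these results require a sign on the curvature at every point. We ask how much of this sign is needed. For $n\ge3$ and maximal volume growth, we show that the curvature may be arbitrary on a compact set and negative of the critical order $r^{-2}$ at infinity, and we find the exact threshold.

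We write $ds^2=g_{i\bar j}dz^id\bar z^j$ and $B_{i\bar jk\bar l}=g_{i\bar j}g_{k\bar l}+g_{i\bar l}g_{k\bar j}$. The inequality $\BK\ge\kappa$ means that $\Rm-\kappa B$ has nonnegative bisectional curvature. Thus $\Rm=B$ for the Fubini--Study metric of holomorphic sectional curvature $4$. Let $(M^n,g)$ be connected and complete, and let $r$ be the distance from a point $p$. Let $\lambda\ge0$ be a continuous nonincreasing function with $\int_0^\infty s\lambda(s)\,ds<\infty$. Our hypotheses are
\begin{align}
\Vol B(x,s)&\ge vs^{2n}&&\text{for some $v>0$ and all $x\in M$, $s>0$},\label{vol}\\
\Ric&\ge-\lambda(r)g,\label{ric}\\
\BK&\ge-c/r^2&&\text{outside a compact set, for some $c<1$}.\label{bk}
\end{align}
When $\Ric\ge0$, condition \eqref{vol} is the usual maximal volume growth.

\begin{thm}\label{stein}
Let $M$ be a Stein manifold of dimension $n\ge3$ with a complete K\"ahler metric satisfying \eqref{vol}--\eqref{bk}. Then $M$ is biholomorphic to $\C^n$.
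\end{thm}

Since the hypotheses are unaffected by blowing up a point, some assumption like Steinness is necessary. Without it we can still determine $M$. By a \emph{resolution} of a normal space we mean a manifold with a proper bimeromorphic map onto that space which is an isomorphism over the complement of a finite set.

\begin{thm}\label{main}
Let $(M^n,g)$, $n\ge3$, be a complete K\"ahler manifold satisfying \eqref{vol}--\eqref{bk}.
\begin{enumerate}
\item[(i)] $M$ is a resolution of $\C^n/\Gamma$, where $\Gamma$ is a finite group of automorphisms of $\C^n$ which fixes a point and acts freely elsewhere.
\item[(ii)] If the holomorphic sectional curvature is also at least $-\lambda(r)$, one can take $\Gamma\subset U(n)$.
\end{enumerate}
\end{thm}

Because $r^2\lambda(r)\to0$, we obtain the following.

\begin{cor}\label{cor}
Let $M^n$, $n\ge3$, be a complete K\"ahler manifold satisfying \eqref{vol}. If $\BK\ge0$ outside a compact set, or more generally if $\BK\ge-\lambda(r)$, then $M$ is a resolution of $\C^n/\Gamma$ for a finite group $\Gamma\subset U(n)$ acting freely on the sphere.
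\end{cor}

\begin{rem}[Sharpness]
The affine quadric of dimension $n$ is Stein and diffeomorphic to $T^*S^n$. It carries Stenzel's Ricci-flat metric \cite{St}, which is asymptotic to a cone whose transverse metric is the symmetric metric on a projective quadric. The curvature of a K\"ahler cone vanishes in the complex radial direction and equals $r^{-2}(\Rm^T-B)$ on horizontal vectors. Here $\Rm^T$ has nonnegative bisectional curvature, so $\BK\ge-(1+o(1))/r^2$. Hence Theorem \ref{stein} fails for each $c>1$. For $n=2$ this is the Eguchi--Hanson metric, with $|\Rm|=O(r^{-6})$, so the theorem fails for surfaces.
\end{rem}

\begin{rem}
We do not remove the volume hypothesis, so our results do not contain the theorem of \cite{O}; nor do they use it. We do not know whether the action in Theorem \ref{main}(i) is always linearizable. Earlier results allowing negative curvature include those of Siu--Yau \cite{SY} on nonpositive curvature with faster than quadratic decay, of Hein--LeBrun \cite{HL} on ALE manifolds, and Liu's compactification theorems \cite{L4}.
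\end{rem}

Formally, \eqref{bk} says that a tangent cone at infinity has positive transverse bisectional curvature. A smooth cone of this kind is a quotient of $\C^n\setminus\{0\}$ by He--Sun \cite{HS}. Our cones are singular, however, and smoothing them by the K\"ahler--Ricci flow preserves a lower curvature bound only up to a large factor. We therefore use the flow twice. The first flow produces a soliton up to an error of infinite order, and preserves the sharp constant in $L^1$ (Section 3). Its K\"ahler quotients by suitable circles are positively curved in the $L^1$ sense, and a second flow makes them positively curved at every point (Section 4). For $n\ge3$ the resulting model annuli are rigid. This gives charts with uniformly contracting transition maps (Section 5), and we conclude by complex dynamics as in \cite{CT1,CT2}, now using the theorem of Bera and Verma \cite{BV}. The idea of evolving Cheeger--Colding functions to detect a soliton comes from work on Ricci flows out of cones \cite{DSS,CLP}.

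\section{Estimates for local flows}

We consider solutions of $\p_tg_{i\bar j}=-R_{i\bar j}$ on a possibly incomplete manifold $N^m$. We put $R=g^{i\bar j}R_{i\bar j}$ and $\Delta=g^{i\bar j}\p_i\p_{\bar j}$, so that $\p_t\,dV=-R\,dV$. A solution is called \emph{controlled} on a set if it satisfies there
\begin{equation}\label{control}
|\Rm|\le\alpha/t,\qquad \operatorname{inj}\ge\sqrt{t/\alpha},\qquad \BK\ge-L .
\end{equation}

\begin{prop}\label{flow}
Let $(N^m,g_0)$ be K\"ahler with $\BK\ge-\Lambda$. Call $x$ admissible if $B_0(x,\rho)\Subset N$ and $\Vol B_0(x,\rho)\ge v$. There are $\alpha,L,T>0$, depending only on $m,\Lambda,\rho,v$, with the following properties.
\begin{enumerate}
\item[(i)] If $U\Subset N$ is an open set of admissible points, there is a solution starting from $g_0$, defined near $\overline U$ for $0\le t\le T$ and controlled on $U$.
\item[(ii)] For each $K$ there is $T_K=T_K(m,\Lambda,\rho,v)>0$ such that the following holds. Let $x$ be admissible, and let a solution starting from $g_0$ satisfy $|\Rm|\le K/t$ and $\BK\ge-K$ on $B_0(x,\rho)\times(0,t_0]$, with $t_0\le T_K$. Then it is controlled on $B_0(x,\rho/2)$ for $t\le t_0$.
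\end{enumerate}
\end{prop}

This is the local theory of Lee and Tam \cite{LT2}, with the bound on $\BK$ given by the estimate of \cite{BCW} in its local form \cite{Ho,LT3}. Existence is stated in \cite{LT2} for balls. The construction repeatedly extends the flow and discards a collar of width $O(\sqrt t)$, and it applies to arbitrary open sets, as in \cite{Ho}.

For the rest of this section the flow is controlled on $B_0(x,\rho)$, with $x$ admissible. Constants may depend on the data above, and $t$ is smaller than such a constant. Shi's estimates give bounded geometry at scale $\sqrt t$. By \cite{ST}, we have $B_t(x,\rho/2)\subset B_0(x,\rho)$, and
\[
d_0-C\sqrt t\le d_t\le e^{Ct}d_0\qquad\text{on }B_0(x,\rho/4).
\]
Thus $g(t)$ and $g(0)$ are locally Gromov--Hausdorff close, with a common lower Ricci bound. The volume convergence theorem \cite{CC2} gives a function $\epsilon(t)\to0$, depending only on the data, such that
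\begin{equation}\label{loss}
\int_0^t\!\!\int_{B'}R\,dV\,dt=\Vol_0B'-\Vol_tB'\le\epsilon(t)
\end{equation}
for every ball $B'=B_0(x,\rho')$ with $\rho'\le\rho/4$.

\begin{lem}\label{heat}
Let $\p_tu=\Delta u$ and $|u|\le\Lambda$ on $B_0(x,\rho)$, and let $u(\cdot,0)$ be $\Lambda$-Lipschitz. Then
\[
|u(x,t)-u(x,0)|\le C\sqrt t,\qquad |\nabla^ku|(x,t)\le C_kt^{(1-k)/2}\quad(k\ge1).
\]
\end{lem}

\begin{proof}
Write $d=d_t(x,\cdot)$. We have $(\p_t-\Delta)d^2\ge-C(1+d/\sqrt t)$ in the barrier sense, by \cite[Lemma 8.3]{P} where $d\ge\sqrt t$ and by Laplacian comparison elsewhere. Hence $q=(d^2+t)^{1/2}+C\sqrt t$ is a supersolution. The maximum principle on $B_0(x,\rho/4)$ gives $|u-u(x,0)|\le Cq$. Now apply interior estimates at scale $\sqrt t$.
\end{proof}

The next lemma depends on the coefficient of $R$ being exactly one.

\begin{lem}\label{L1}
Let $w$ be continuous, with $0\le w\le\Lambda/t$, and suppose that weakly
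\[
(\p_t-\Delta)w\le(R+\Lambda t^{-1/2})w+f,\qquad f\ge0 .
\]
Put $B'=B_0(x,\rho/4)$. For every $k$,
\[
\int_{B_0(x,\rho/10)}w\,dV_t\le C_k\Big(\int_{B'}w\,dV_0+\int_0^t\!\!\int_{B'}f\,dV\,dt+t^k\Big).
\]
If $f=0$, then $w(x,t)\le C_k\big(t^{-m}\int_{B'}w\,dV_0+t^k\big)$.
\end{lem}

\begin{proof}
Solve the heat equation on a smooth domain containing $B_0(x,\rho/2)$ with initial and boundary values $d_0(x,\cdot)$, and compose the solution with a cutoff. By Lemma \ref{heat} we obtain $0\le\phi\le1$, supported in $B'$ and equal to one on $B_0(x,\rho/10)$, with $|\nabla\phi|\le C$ and $|\p_t\phi|+|\Delta\phi|\le Ct^{-1/2}$. Separating the cases $\phi\ge t^{1/8}$ and $\phi<t^{1/8}$, we get
\[
(\p_t+\Delta)\phi^l\le C_lt^{-1/2}\phi^{l-2}\le C_l\big(t^{-3/4}\phi^l+t^{(l-6)/8}\big).
\]
The term $Rw$ cancels the derivative of the volume form, so
\[
\frac d{dt}\int\phi^lw\,dV\le C_lt^{-3/4}\int\phi^lw\,dV+\int_{B'}f\,dV+C_lt^{(l-14)/8}.
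\]
Gronwall's inequality, with $l$ large, proves the first assertion. The second follows from the parabolic mean value inequality at scale $\sqrt t$.
\end{proof}

Let $s(x,t)$ be the least real number such that $\BK\ge-s$ at $(x,t)$.

\begin{lem}\label{curv}
In the barrier sense, and hence weakly, $(\p_t-\Delta)s\le Rs_++Cs_+^2$.
\end{lem}

\begin{proof}
Where $s>0$ this is \cite[Proposition 2.2]{BCW}. Suppose $s\le0$. In evolving unitary frames, $(\p_t-\Delta)\Rm=\mathcal Q(\Rm)$ with $\mathcal Q$ quadratic. The tensor $S=\Rm+sB$ has nonnegative bisectional curvature, which vanishes on some pair of unit vectors $V,W$. On $(V,\bar V,W,\bar W)$,
\[
\mathcal Q(\Rm)=\mathcal Q(S)+s^2\mathcal Q(B)-s\big(S_{V\bar V}+S_{W\bar W}+2\operatorname{Re}(S_{V\bar W}\langle W,V\rangle)\big),
\]
where $S_{i\bar j}\ge0$ is the Ricci contraction of $S$. The first term is nonnegative by Mok's null vector inequality \cite{Mo}. The other two are nonnegative as well.
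\end{proof}

\section{Local limit solution}

From now on $M$ satisfies the hypotheses of Theorem \ref{main}, with $0<c<1$. Fix $r_j\to\infty$ and numbers $0<a\le1/100$ and $b\ge100$. Put
\[
g_j=r_j^{-2}g,\qquad d_j=r/r_j,\qquad N_j=\{a/8<d_j^2<8b\}.
\]
Constants may depend on $a$ and $b$, but not on $j$.

\begin{lem}\label{CC}
There are smooth functions $h_j$ on $N_j$ with $|\nabla h_j|\le C$, $\sup|h_j-d_j^2|\to0$, and
\[
\int_{N_j}\Big(|\p\bar\p h_j-g_j|+|\nabla^{2,0}h_j|+\big||\p h_j|^2-h_j\big|\Big)dV_{g_j}\to0 .
\]
\end{lem}

\begin{proof}
Compare $M$ with the rotationally symmetric model given by \eqref{ric}. Its warping function $f$ satisfies $f'(\infty)<\infty$ and $rf'/f\to1$. Hence $\Delta d_j^2\le n+o(1)$ on every fixed annulus, and $r^{-2n}\Vol B(p,r)$ has a finite limit. For $\eta\in C_c^\infty(0,\infty)$ the existence of this limit gives
\[
\int\eta(d_j^2)(\Delta d_j^2-n)=-\int\big(\eta'(d_j^2)d_j^2+n\eta(d_j^2)\big)dV_{g_j}\to0 .
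\]
So $\Delta d_j^2-n\to0$ in total variation on every fixed annulus. This is the situation of \cite[Section 4]{CC1}. One solves $\Delta h_j=n$ on a larger annulus with boundary values $d_j^2$. The assertions follow as there, from integration by parts, the gradient estimate, and Bochner's formula with a cutoff.
\end{proof}

Let $g_j(t)$ be the controlled flow on $N_j$ given by Proposition \ref{flow}(i). Let $u=u_j$ solve the heat equation with initial and boundary values $h_j$ on a smooth domain containing $\{a/6\le d_j^2\le6b\}$. Define
\[
E_{k\bar l}=u_{k\bar l}-g_{k\bar l}-tR_{k\bar l},\qquad F_{kl}=\nabla_k\nabla_lu,\qquad Q=|\p u|^2-u+nt+t^2R .
\]

\begin{lem}\label{soliton}
There are $T>0$ and $\epsilon_j\to0$ such that, for every $k$,
\[
|E|+|F|+|Q|\le C_k(\epsilon_jt^{-n}+t^k)\qquad\text{on }\{a/4\le d_j^2\le4b\}\times(0,T].
\]
\end{lem}

\begin{proof}
Both the Hessian of $u$ and $g+t\Ric$ solve the Lichnerowicz heat equation. In evolving unitary frames we therefore have
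\[
(\p_t-\Delta)E_{k\bar l}=R_{k\bar lq\bar p}E_{p\bar q},\qquad(\p_t-\Delta)F_{kl}=-R_{k\bar pl\bar q}F_{pq}.
\]
The tensor $S=\Rm+LB$ has nonnegative bisectional curvature, and its Ricci contraction lies between $0$ and $(R+C)g$. If $E$ is diagonal with entries $e_k$, then
\[
\sum S_{k\bar kl\bar l}e_ke_l\le\sum S_{k\bar k}e_k^2\le(R+C)|E|^2 .
\]
By the Demailly--Skoda inequality \cite{DS}, $S_{k\bar pl\bar q}+S_{k\bar p}g_{l\bar q}$ is Nakano semipositive. Hence
\[
-S_{k\bar pl\bar q}F_{pq}\overline{F_{kl}}\le(R+C)|F|^2 .
\]
So $|E|$ and $|F|$ are subsolutions of $\p_t-\Delta-(R+C)$.

Next, $(\p_t-\Delta)|\p u|^2=-|F|^2-|u_{k\bar l}|^2$ and $(\p_t-\Delta)R=|\Ric|^2$. These give
\[
(\p_t-\Delta)Q=-|F|^2-|E|^2-2\langle E,g+t\Ric\rangle .
\]
By Lemma \ref{heat}, $w=|E|+|F|+|Q|\le Ct^{-1/2}$. Since $R\ge-C$, it follows that $(\p_t-\Delta)w\le(R+Ct^{-1/2})w$. Apply Lemmas \ref{L1} and \ref{CC}.
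\end{proof}

We pass to a subsequential smooth Cheeger--Gromov limit for $0<t\le T$. This gives a complex manifold, possibly disconnected, with a flow $g(t)$ and a solution $u$ of the heat equation. It also gives smooth embeddings $\Phi_j$ into $M$ with $\Phi_j^*J_M\to J$ smoothly. By Lemma \ref{heat}, $u(\cdot,t)$ converges uniformly as $t\to0$ to a continuous function $u_0$, and $d_j^2\circ\Phi_j\to u_0$ uniformly. The set $\{a/2\le u_0\le2b\}$ is compact, and the images of the $\Phi_j$ contain $\{a\le d_j^2\le b\}$.

We call a tensor $O(t^\infty)$ if it and all its derivatives, measured in a fixed metric, are $O(t^k)$ for all $k$. One may equally measure them in $g(t)$, since Shi's estimates show that $g(t)^{\pm1}$ and their derivatives grow at most like powers of $1/t$. Lemma \ref{soliton} and interpolation give, in the limit,
\begin{equation}\label{flat}
E,\ F,\ Q=O(t^\infty).
\end{equation}
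In particular $u(\cdot,t)$ is strictly plurisubharmonic for small $t$.

Choose $0<\sigma<1/8$ such that $c'=c/(1-4\sigma)<1$, and put $\ell=(s-c')_+$.

\begin{lem}\label{defect}
There are times $t_k\to0$ such that
\[
\int_{\{|u_0-1|\le2\sigma\}}(\ell+t_k|\Rm|)\,dV_{t_k}\to0 .
\]
\end{lem}

\begin{proof}
On $N_j$ we have $|\Rm|\le C(R+C)$, and Lemma \ref{curv} gives $(\p_t-\Delta)\ell\le C(R+C)$. By \eqref{bk}, $\ell=0$ at $t=0$ wherever $d_j^2\ge1-4\sigma$. Cover $\{|d_j^2-1|\le3\sigma\}$ by a bounded number of small balls. By \eqref{loss} and Lemma \ref{L1}, the integrals $\int\ell\,dV_t$ and $\int_0^t\int|\Rm|\,dV\,dt$ over this set tend to zero with $t$, uniformly in $j$. Pass to the limit, and choose a suitable $t_k\in[2^{-k-1},2^{-k}]$.
\end{proof}

\begin{lem}\label{field}
There is a holomorphic vector field $X=\nabla^{1,0}u+O(t^\infty)$, independent of $t$, whose complex flow satisfies
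\begin{equation}\label{homog}
u_0\circ\exp(\tau X)=e^{2\operatorname{Re}\tau}u_0 .
\end{equation}
On each component $\mathcal A$ of $\{a/2<u_0<2b\}$, the field $\xi=\sqrt{-1}(X-\bar X)$ generates a dense subgroup of a compact torus $\mathbb T$ of automorphisms. Moreover $\xi u$ and $\mathcal L_\xi g(t)$ are $O(t^\infty)$.
\end{lem}

\begin{proof}
Let $X(t)=\nabla^{1,0}u$. Then $\bar\p X(t)$ is given by $\bar F$. By the Ricci identity, $\p_tX(t)$ is given by the divergence of $\bar F$. So \eqref{flat} shows that $X(t)=X+O(t^\infty)$ with $X$ holomorphic. Since $\nabla X(t)=(u_{k\bar l})$ is Hermitian, $\mathcal L_\xi g=O(t^\infty)$. Also
\[
Xu=u-nt-t^2R+O(t^\infty).
\]
This gives $\xi u=O(t^\infty)$ and, on letting $t\to0$, equation \eqref{homog}.

Thus $\xi$ is complete on $\mathcal A$, with relatively compact orbits. Since $\mathcal A$ carries a bounded strictly plurisubharmonic function, it is Kobayashi hyperbolic \cite{Si}. Its automorphism group is therefore a Lie group acting properly, and the closure of the flow of $\xi$ is a compact torus.
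\end{proof}

\section{Reduction by a circle action}

In this section we identify the limit as a complex manifold.

\begin{thm}\label{model}
Let $r_j,a,b$ be as above. After passing to a subsequence, there are a compact complex manifold with boundary $Y$, a smooth function $\mu:Y\to[a,b]$, and smooth embeddings $\Phi_j:Y\to M$ with the following properties.
\begin{enumerate}
\item[(i)] $\mu$ is strictly plurisubharmonic, has no critical points, and $\p Y=\mu^{-1}\{a,b\}$.
\item[(ii)] $\Phi_j^*J_M\to J$ smoothly, $|d_j^2\circ\Phi_j-\mu|<a/2$, and $\Phi_j(Y)$ contains $\{3a/2\le d_j^2\le b-a\}$.
\item[(iii)] Each component of $Y$ is biholomorphic to $(\overline\Omega_b\setminus\Omega_a)/\Gamma$, where $\Gamma\subset U(n)$ is finite and acts freely on the sphere. Here $\Omega_s\ni0$ is a bounded strictly pseudoconvex domain in $\C^n$, diffeomorphic to a ball, whose boundary lies over $\{\mu=s\}$.
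\item[(iv)] In these coordinates $X=\sum w_iz_i\,\p/\p z_i$, with $w_i>0$.
\end{enumerate}
\end{thm}

By \eqref{homog} there are only finitely many components $\mathcal A$, and we treat them one at a time. Estimates below are on the compact $\mathbb T$-invariant set $\mathcal A\cap\{2a/3\le u_0\le3b/2\}$.

\begin{lem}\label{circle}
Let $k$ be given. For small $t$ there are a circle in $\mathbb T$, with generator $\xi'=\sqrt{-1}(X'-\bar X')$, and a K\"ahler metric $\hat g$ and a real function $\mu$ invariant under it, such that $X'=\nabla^{1,0}_{\hat g}\mu$ and
\[
\|\hat g-g(t)\|_{C^2}+\|\mu-u(t)\|_{C^2}+\|X'-X\|_{C^2}\le t^k .
\]
The norms may be taken in a fixed metric or in $g(t)$.
\end{lem}

\begin{proof}
Write $\mathbb T=\mathbb R^q/\mathbb Z^q$, and let $K$ be large. Dirichlet's theorem gives an integer $1\le P\le t^{-K}$ and $\xi'\in P^{-1}\mathbb Z^q$ with $P|\xi'-\xi|\le Ct^{K/q}$. Every element of the circle generated by $\xi'$ has the form
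\[
\exp(\theta\xi)\exp(\theta(\xi'-\xi)),\qquad0\le\theta\le P .
\]
Measure tensors in a fixed $\mathbb T$-invariant metric, and let $\omega$ be the K\"ahler form of $g(t)$. By Lemma \ref{field}, the first factor changes $\omega$, $u$ and $\log\omega^n$ by $P\cdot O(t^\infty)$. The second changes them by $O(t^{K/q-C})$ in $C^4$, with $C$ independent of $K$.

Let $\hat u$ and $\log\hat\Omega$ be the averages of $u$ and $\log\omega^n$ over the circle. Set
\[
\hat\omega=\ddb\,\hat u+t\ddb\log\hat\Omega,\qquad\mu=X'\hat u+t\operatorname{div}_{\hat\Omega}X' .
\]
Invariance makes $\mu$ real, and differentiation gives $\hat g_{i\bar j}X'^i=\p_{\bar j}\mu$. Up to errors $O(t^{K/q-C})$, the form $\hat\omega$ equals $\omega+E$, and $\mu$ equals
\[
|\p u|^2+t\Delta u=u+Q+t\operatorname{tr}E .
\]
Now use \eqref{flat} and take $K$ large.
\end{proof}

Apply this lemma, with a fixed large exponent, at the times $t=t_k$ of Lemma \ref{defect}. Then
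\begin{equation}\label{mu}
\mu_{i\bar j}=\hat g_{i\bar j}+tR_{i\bar j}+O(t),\qquad|X'|^2=\mu+O(t).
\end{equation}
In particular $\mu$ is strictly plurisubharmonic and has no critical points, and $|\nabla X'|\le C$. By the coarea formula there is a level $\Sigma_k=\{\mu=s_k\}$, with $1-\sigma\le s_k\le1$, such that
\begin{equation}\label{level}
\int_{\Sigma_k}\big(\ell+t(1+|\Rm|)\big)\to0 .
\end{equation}

Let $D_k=\Sigma_k/S^1$, a compact K\"ahler orbifold with the reduced metric. The second fundamental form of $\Sigma_k$ is $\nabla^2\mu/|\nabla\mu|$, and $\nabla^2\mu$ is $J$-invariant. The Gauss and O'Neill formulas therefore give, on horizontal vectors,
\[
R^{D}_{i\bar jp\bar q}=\hat R_{i\bar jp\bar q}+|X'|^{-2}(\mu_{i\bar j}\mu_{p\bar q}+\mu_{i\bar q}\mu_{p\bar j}).
\]
Put $\delta=1-c'>0$. By \eqref{mu} and $s_k\le1$,
\begin{equation}\label{quot}
\BK(D_k)\ge\delta-\ell-Ct(1+|\Rm|).
\end{equation}
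The right side is bounded below independently of $k$, by \eqref{control}.

The orbifolds $D_k$ may collapse, because the circles may be long. Their local charts do not.

\begin{lem}\label{slice}
There are $\rho_1,v_1>0$ such that, for large $k$, every point of $D_k$ is the image of a point $x$ under a local isometry of orbifolds $S\to D_k$, where $S$ is a K\"ahler manifold and
\[
B^S(x,\rho_1)\Subset S,\qquad\Vol B^S(x,\rho_1)\ge v_1 .
\]
Moreover $\int_S(s+\delta)_+\,dV\to0$ uniformly as $k\to\infty$, where $s$ refers to the curvature of $S$.
\end{lem}

\begin{proof}
Let $x\in\Sigma_k$. We have $X'\to X\ne0$. So we can choose a complex hypersurface $S$ through $x$ and a flow box
\[
U=\{\exp(\tau X')y:\ y\in S,\ |\tau|<\rho\},
\]
both of a size independent of $k$ and $x$ in the fixed metric. Since $\mu\to u_0$ uniformly, we may take $S$ so small that each plaque meets $\Sigma_k$ at some real $\tau$ with $|\tau|<\rho/2$. This defines the map $S\to D_k$, and we give $S$ the pullback metric.

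Let $\pi:U\to S$ be the projection. Because $|\nabla X'|\le C$, the maps $\exp(\tau X')$ are uniformly bi-Lipschitz for $\hat g$ when $\tau$ is bounded. Hence $d\pi$ is uniformly bi-Lipschitz on the orthogonal complement of $X'$. The plaques have bounded area. Since $\Ric\ge-C$, we have $\hat g\ge C^{-1}g(T)$. So a $\hat g$-ball about $x$ of fixed radius is relatively compact in $U$. Lifting curves horizontally, we find $\rho_1$ with $B^S(x,\rho_1)\Subset S$.

This ball contains $\pi(B_{\hat g}(x,\rho_1/C))$. For large $k$, the volume of $B_{\hat g}(x,\rho_1/C)$ is bounded below by \eqref{vol} and \eqref{loss}. The coarea formula now gives $v_1$. Finally, $U\cap\Sigma_k$ fibers over $S$ by arcs of length bounded below. The last assertion follows from \eqref{level} and \eqref{quot}.
\end{proof}

\begin{lem}\label{positive}
For large $k$, the orbifold $D_k$ has a K\"ahler metric of positive bisectional curvature.
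\end{lem}

\begin{proof}
Run the K\"ahler--Ricci flow on $D_k$, with time variable $\tau$, and pull it back to the charts of Lemma \ref{slice}. Let $\alpha,L$ be the constants of Proposition \ref{flow} for these charts, and take $K=2(\alpha+L)$. As long as $|\Rm|\le K/\tau$ and $\BK\ge-K$ on $D_k$, and $\tau\le T_K$, part (ii) of that proposition strictly improves both bounds at every point. By continuity, the flow exists and is controlled up to the time $T_K$, which is independent of $k$.

By Lemma \ref{curv}, $w=(s+\delta)_+$ satisfies $(\p_\tau-\Delta)w\le(R+C)w$. Lemmas \ref{L1} and \ref{slice} give
\[
w\le C(\epsilon_k\tau^{1-n}+\tau)\quad\text{on }D_k,\qquad\epsilon_k\to0 .
\]
Choose first $\tau$ small and then $k$ large. We obtain $w<\delta$, that is, $s<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Fix a large $k$ and let $Y=\{a\le\mu\le b\}$. Then (i) and (ii) hold. Write $\Sigma=\Sigma_k$ and $D=D_k$, and let $\omega_D$ be the metric of Lemma \ref{positive}.

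The flow of $X'+\bar X'$ identifies our component of $Y$ with a subset of $P=\Sigma\times\mathbb R$. The complex structure extends to $P$ by translation invariance, and $P$ becomes a $\C^*$-orbibundle over $D$. Let $\varrho$ be twice the $\mathbb R$-coordinate. The form $\ddb\varrho$ descends to $D$, and it is positive there because $\Sigma$ is strictly pseudoconvex. By the Bochner formula, every harmonic $(1,1)$-form on $(D,\omega_D)$ is a multiple of $\omega_D$. Hence $\ddb(\varrho+f)=\kappa\omega_D$ for some function $f$ on $D$ and some $\kappa>0$.

It follows that $\ddb e^{\varrho+f}$ makes $P$ the K\"ahler cone of a compact Sasaki manifold with positive transverse bisectional curvature. Its fundamental group $\Gamma$ is finite, by Myers' theorem after a transverse homothety. The theorem of He and Sun \cite{HS} states that the K\"ahler cone of a compact simply connected Sasaki manifold with positive transverse bisectional curvature is biholomorphic to $\C^n\setminus\{0\}$. So $P=(\C^n\setminus\{0\})/\Gamma$.

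The end $\varrho\to-\infty$ corresponds to the origin, since $e^{\varrho+f}$ is plurisubharmonic, nonconstant and bounded on that end. The group $\Gamma$ commutes with a finite cover of $\mathbb T$, and by Hartogs' theorem both act on $\C^n$, fixing $0$. Linearize them near $0$ by averaging, with the torus diagonal. The backward flow of $X'$ contracts $\C^n$ to $0$, so the linearization extends to all of $\C^n$. The levels of $\mu$ are transverse to this linear contraction, which proves (iii). On each coordinate axis $u_0$ increases outwards across the shell, so \eqref{homog} gives $w_i>0$.
\end{proof}

\section{Transition maps}

We now fill in the annuli. In the setting of Theorem \ref{model}, put
\[
G_j(s)=\{d_j^2<2a\}\cup\Phi_j\{\mu<s\},\qquad3a\le s\le b/2 .
\]
This is a connected, relatively compact domain with boundary $\Phi_j\{\mu=s\}$. For large $j$ it is strictly pseudoconvex. In dimension at least two such a domain has connected boundary, so $Y$ is connected.

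\begin{lem}\label{contract}
There is a resolution $\pi:M\to M_0$ of a normal space $M_0$ such that $\pi(G_j(s))$ is Stein for large $j$.
\end{lem}

\begin{proof}
Suppose there are compact irreducible analytic sets $Z_j$ of positive dimension with $r_j=\max_{Z_j}r\to\infty$. Apply Theorem \ref{model} to this sequence. The strictly plurisubharmonic function $\mu\circ\Phi_j^{-1}$ then has a local maximum on $Z_j$, which is impossible. So all such sets lie in one ball, hence in one strictly pseudoconvex domain. Contract the maximal compact analytic set of that domain \cite{G}.
\end{proof}

The next lemma is where we need $n\ge3$.

\begin{lem}\label{fill}
For large $j$ there are $\Gamma$-equivariant embeddings $\psi_j:\overline\Omega_b\setminus\Omega_a\to\C^n$, holomorphic for the lift of $\Phi_j^*J_M$ and converging smoothly to the identity. If $\Omega^j_s$ is the domain bounded by $\psi_j(\p\Omega_s)$, they induce biholomorphisms
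\[
\Omega_s^j/\Gamma\cong\pi(G_j(s)).
\]
\end{lem}

\begin{proof}
We use Hamilton's stability theorem \cite{Ha}. It applies to a compact smooth domain $Z$ in a complex manifold, if $H^1(Z,TZ)=0$ and the Levi form of $\p Z$ never has exactly one negative eigenvalue. It states that every nearby complex structure on $Z$ is induced by an embedding close to the identity.

On our shell the Levi form is positive on the outer boundary and has $n-1\ge2$ negative eigenvalues on the inner one. The tangent bundle is trivial, and $\bar\p$ is solvable on $(0,1)$-forms smoothly up to the boundary, because $1\le n-2$ \cite{Sh}. This gives $\psi_j$. We make it equivariant by replacing it with $|\Gamma|^{-1}\sum\gamma^{-1}\psi_j\gamma$.

The normal Stein spaces $\Omega_s^j/\Gamma$ and $\pi(G_j(s))$ now have biholomorphic boundary collars. By Hartogs' theorem, this map and its inverse extend to mutually inverse holomorphic maps.
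\end{proof}

If $\Gamma$ is trivial, then $M_0$ is smooth; we put $W=M_0$ and $o=\pi(p)$. Otherwise $M_0$ has exactly one singular point. By Lemma \ref{fill}, its regular part is exhausted by domains whose fundamental group is the local fundamental group $\Gamma$ of that point. Let $W$ be the universal cover of the regular part, completed by one point $o$.

In both cases $W$ is a complex manifold with $W/\Gamma=M_0$, and $\Gamma$ fixes $o$ and acts freely elsewhere. The preimage of $\pi(G_j(s))$ in $W$ is biholomorphic to $\Omega^j_s$. The pair $(W,\Gamma)$ does not depend on the sequence $r_j$. For large $r$, let $W(r)$ be the preimage of $\pi(B(p,r))$. It is open and connected.

\begin{lem}\label{charts}
For each $\Lambda\ge2$ there is $C_\Lambda$ with the following property. For all large $r$ there is an injective holomorphic map $z:W(\Lambda r)\to\C^n$ such that $z(o)=0$, $|z|\le C_\Lambda$, and $z(W(r))$ contains the $C_\Lambda^{-1}$-neighborhood of $z(W(r/2))$.
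\end{lem}

\begin{proof}
It suffices to find such a constant along a subsequence of any $r_j\to\infty$. Apply Lemma \ref{fill} with $a=1/100$ and $b=100\Lambda^2$. Then
\[
W(r_j/2)\subset\Omega^j_{1/3},\qquad\Omega^j_{2/3}\subset W(r_j),\qquad W(\Lambda r_j)\subset\Omega^j_{b/2}.
\]
Since $\Omega^j_s\to\Omega_s$, these charts have the required properties after a translation.
\end{proof}

Let $\mathbb B$ be the unit ball of $\C^n$.

\begin{lem}\label{trans}
There are injective holomorphic maps $\varphi_k:\mathbb B\to W$, with $\varphi_k(0)=o$, whose images increase and exhaust $W$, such that the maps $F_k=\varphi_{k+1}^{-1}\circ\varphi_k$ satisfy
\[
|F_k(z)|\le|z|/2,\qquad\|F_k'(0)^{-1}\|\le C,
\]
with $C$ independent of $k$.
\end{lem}

\begin{proof}
Let $z_r$ be the chart of Lemma \ref{charts} with $\Lambda=2$. In this chart, any two points of $W(r/2)$ are joined inside $W(r)$ by a chain of boundedly many balls of fixed radius. The Schwarz lemma gives $\theta<1$, independent of large $r$, such that
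\begin{equation}\label{decay}
\sup_{W(r/2)}|f|\le\theta\sup_{W(r)}|f|\qquad\text{for }f\in\mathcal O(W(r)),\ f(o)=0 .
\end{equation}
Choose $\Lambda=2^l$ with $C_2^2\theta^l\le1/2$. Put $\rho_k=\Lambda^k\rho_0$, with $\rho_0$ large, and $\varphi_k(z)=z_{\rho_k}^{-1}(z/C_2)$. Then \eqref{decay} gives
\[
\varphi_k(\mathbb B)\subset W(\rho_k)\subset\varphi_{k+1}(\tfrac12\overline{\mathbb B}).
\]
This proves the exhaustion and, by the Schwarz lemma, the first estimate.

For the second, let $z':W(\rho_{k+1})\to\C^n$ be the chart of Lemma \ref{charts} for this $\Lambda$ and $r=\rho_k$. Near $0$,
\[
F_k^{-1}=C_2\,(z_{\rho_k}\circ z'^{-1})\circ(z'\circ\varphi_{k+1}).
\]
Both factors are uniformly bounded on balls of fixed radius, so Cauchy's estimate applies.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Lemma \ref{trans}, $W$ is the abstract basin of the maps $F_k$, and these satisfy $A|z|\le|F_k(z)|\le|z|/2$ on a fixed ball, for some $A>0$. Such a basin is biholomorphic to the basin of attraction of a sequence of automorphisms $G_k$ of $\C^n$ with
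\[
A'|z|\le|G_k(z)|\le B'|z|,\qquad0<A'<B'<1,
\]
on a fixed ball (\cite{FS}; see also \cite{AA}). Bera and Verma \cite{BV} proved that every basin of the latter kind is biholomorphic to $\C^n$. So $W\cong\C^n$, and $M$ is a resolution of $W/\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stein}]
A Stein manifold has no compact analytic sets of positive dimension, so $M=M_0$ is smooth. Hence $\Gamma$ is trivial and $M=W\cong\C^n$.
\end{proof}

For part (ii) we need a single model for all annuli.

\begin{lem}\label{blowdown}
Every sequence $r_j\to\infty$ has a subsequence with the following property. There are a field $X=\sum w_iz_i\p/\p z_i$ with $w_i>0$, and a continuous function $u_0$ on $\C^n$, positive off the origin and satisfying \eqref{homog}. There are also injective holomorphic maps $z_j:W(\Lambda_jr_j)\to\C^n$, with $\Lambda_j\to\infty$, which are equivariant for a unitary action of $\Gamma$ commuting with $X$. For $0<s'<s<s''$ and large $j$,
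\[
\{u_0\le s'^2\}\subset z_j(W(sr_j))\subset\{u_0\le s''^2\}.
\]
\end{lem}

\begin{proof}
Apply Theorem \ref{model} and Lemma \ref{fill} with $(a,b)=(1/k,k)$, for every integer $k\ge100$, along a diagonal subsequence. Each $k$ gives a model with the stated properties in its own range of $s$.

By Montel's theorem, the changes of chart between two models subconverge to an equivariant biholomorphism of sublevel sets, which preserves $u_0$ on the common annulus. Identify the models by this map. By \eqref{homog} and the product formula for flows, the complex flow of the difference of the two fields $X$ preserves the compact levels of $u_0$. Its orbits are bounded entire curves, so the two fields agree. The identification therefore extends by homogeneity to an automorphism of $\C^n$. Use these automorphisms to identify all the models, and let $k$ tend to infinity slowly with $j$.
\end{proof}

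\begin{proof}[Proof of Theorem \ref{main}(ii)]
For $f\in\mathcal O(W(R))$ and large $r<R$, put $m_f(r)=\sup_{W(r)}|f|$. We use Liu's three circle theorem for a radial lower bound on holomorphic sectional curvature \cite{L1}. Its proof is a maximum principle which applies to any plurisubharmonic function, in particular to $\max_\gamma\log|f\circ\gamma|$ regarded as a function on $M$. It shows that $\log m_f$ is convex in a fixed increasing function $\varrho(r)$. Here $\varrho'$ is a multiple of the reciprocal of the comparison warping function. Since $\int s\lambda\,ds<\infty$, we may normalize $r\varrho'(r)\to1$.

Let $\mathcal P_d$ be the space of $f\in\mathcal O(W)$ with $m_f=O(e^{d\varrho})$. By convexity, this means that $\log m_f$ has slope at most $d$ in $\varrho$. Take a sequence as in Lemma \ref{blowdown}. Let $\mathcal Q_d$ be the space of polynomials of degree at most $d$, where $z_i$ has weight $w_i$. We claim that
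\begin{equation}\label{dim}
\dim\mathcal P_d=\dim\mathcal Q_d .
\end{equation}

Take a finite dimensional subspace of $\mathcal P_d$, transplant it by $z_j$, and choose a basis orthonormal in $L^2(\{u_0<1\})$. The slope bound makes these bases locally bounded. Their limits are orthonormal entire functions which are $O(u_0^{d/2})$ at infinity, so they lie in $\mathcal Q_d$. Hence $\dim\mathcal P_d\le\dim\mathcal Q_d$.

Conversely, for $q\in\mathcal Q_d$ and fixed $s>1$, we have $m_{q\circ z_j}(sr_j)\le Cs^dm_{q\circ z_j}(r_j)$ for large $j$, with $C$ independent of $q$ and $s$. By convexity, the slope of $\log m_{q\circ z_j}$ is at most $d+o(1)$ for $r\le r_j$. Choose bases of $\mathcal Q_d\circ z_j$ orthonormal on a fixed domain $W(r_0)$. They subconverge to an orthonormal set in $\mathcal P_d$. This proves \eqref{dim}.

The first half of this argument now shows that each element of $\mathcal Q_d$ is a locally uniform limit of functions $f_j\circ z_j^{-1}$ with $f_j\in\mathcal P_d$. Approximate the coordinates in this way, average over $\Gamma$, and fix a large $j$. We obtain an equivariant map $f=(f_1,\dots,f_n):W\to\C^n$, with $f_i\in\mathcal P_{w_i}$, whose Jacobian is not identically zero. The monomials in the $f_i$ are linearly independent. By \eqref{dim}, those of weight at most $d$ span $\mathcal P_d$.

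Let $d=\max w_i$. Any two points of $W$ lie in $W(r_j)$ for large $j$, and the approximations to the coordinates are injective there. So $\mathcal P_d$ separates points, and $f$ is injective.

It remains to show that $f$ is proper. Let $x_j\to\infty$ in $W$, and apply the preceding argument to the radii $r_j$ with $x_j\in\p W(r_j)$. Along a subsequence we get $h_j\in\mathcal P_{d'}$, for a fixed $d'$, with
\[
h_j(o)=0,\qquad m_{h_j}(r_j)\le C,\qquad|h_j(x_j)|\ge1 .
\]
By \eqref{decay}, $h_j\to0$ on compact sets. So the coefficients of $h_j$, as a polynomial of bounded degree in $f$, tend to zero. Hence $f(x_j)$ is unbounded.

Thus $f:W\to\C^n$ is proper and injective, and so it is a biholomorphism. It carries the action of $\Gamma$ to a unitary one.
\end{proof}

\end{document}
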